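# A Runge theorem for compactly supported rotating Euler flows in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\subset\mathbb R^2$ be compact with connected complement. Consider a stationary or uniformly rotating Euler flow defined near $K$, whose vorticity is a smooth function of its relative stream function. We prove that it is a $C^k(K)$-limit of exact Euler flows on $\mathbb R^2$ with the same angular velocity and with compactly supported velocity. The approximating flows can be taken in any Gevrey class of order $\sigma>2$. In particular, compactly supported flows can have closed streamlines approximating any smooth Jordan curve.

## 1. Introduction

Write $\nabla^\perp=(-\partial_2,\partial_1)$, and call a function $\phi$ *steady* if
$$\nabla^\perp\phi\cdot\nabla\Delta\phi=0 .$$
The field $v_0=\nabla^\perp\phi+\Omega x^\perp$ generates a solution of the incompressible Euler equations rotating with angular velocity $\Omega$ if and only if $\phi$ is steady. Stationary flows are the case $\Omega=0$. By *streamlines* we mean regular level curves of $\phi$.

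The elementary flows with compactly supported $v_0$ are *locally radial*: the set $\{\nabla\phi\ne0\}$ is covered by disjoint open annuli, on each of which $\phi$ is radial about the centre of the annulus.

### Previous results

The main known constructions of compactly supported flows that are not locally radial are the following.

- Gómez-Serrano, Park and Shi [4] found stationary examples of vortex patch type.
- Enciso, Fernández and Ruiz found stationary examples of class $C^k$ for each finite $k$ [2]. They deduced the existence of rotating $C^k$ examples for every $\Omega$ [1, Theorem 1].
- Enciso and Fernández [3] recently obtained $C^\infty$ examples, both stationary and rotating. To my knowledge this is the best previous result.

The stationary flows in these works bifurcate from special radial flows, and the rotating ones are built from them. The construction in [3] is modelled on the flat profile $\exp(-\log^2t)$, which lies in no Gevrey class.

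### New results

We replace the existence of particular examples by a density theorem, and we improve the regularity. A smooth function $u$ belongs to the Gevrey class $\mathrm{Gev}^\sigma$ if locally $|\partial^\alpha u|\le C^{|\alpha|+1}|\alpha|!^\sigma$ for all $\alpha$.

**Theorem 1.** *Let $K\subset\mathbb R^2$ be compact with connected complement. Let $\phi_*$ be smooth on an open set $O\supset K$. Suppose that on each component of $O$,*
$$\Delta\phi_*=F_*(\phi_*)$$
*for some $F_*\in C^\infty(\mathbb R)$, which may depend on the component.*

*Then for all $\Omega\in\mathbb R$, $\sigma>2$, $k\in\mathbb N$ and $\varepsilon>0$ there is a steady $\phi\in\mathrm{Gev}^\sigma(\mathbb R^2)$ such that $v_0=\nabla^\perp\phi+\Omega x^\perp$ has compact support and*
$$\|\nabla\phi-\nabla\phi_*\|_{C^k(K)}<\varepsilon .$$

No symmetry, smallness, nondegeneracy or boundary condition is imposed on $\phi_*$.

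**Corollary 2.** *Fix $\Omega\in\mathbb R$, $\sigma>2$ and $k\in\mathbb N$. Let $\mathcal E$ be the set of flows rotating with angular velocity $\Omega$ whose velocity is compactly supported and of class $\mathrm{Gev}^\sigma$.*

*(a) Let $\phi_*$ be any smooth steady function defined near a point where $\nabla\phi_*\neq0$. On a fixed disc about that point, $\nabla^\perp\phi_*+\Omega x^\perp$ is a $C^k$-limit of initial velocities of flows in $\mathcal E$.*

*(b) Let $C_1,\dots,C_m$ be smooth Jordan curves bounding disjoint closed regions. There are flows in $\mathcal E$ with closed streamlines arbitrarily $C^k$-close to $C_1,\dots,C_m$.*

*(c) The set $\mathcal E$ contains flows that are not locally radial.*

Part (c) alone strengthens [1, Theorem 1] and the planar existence theorem of [3].

The topological hypothesis on $K$ cannot be dropped (Section 8). Analytic regularity is incompatible with compact support, and I do not treat the range $1<\sigma\le2$. As usual in Runge-type theorems, the approximating flows may be large away from $K$.

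### Method

We shrink the given flow and place it at the centre of a point vortex equilibrium. Small changes of the positions and strengths of the vortices preserve the equilibrium and produce any small harmonic Taylor polynomial of degree $N$ at the centre. After rescaling, "small" becomes "arbitrary". This freedom lets us cancel the influence on $K$ of all the vorticity created elsewhere. The point vortices are replaced by smooth cores, and a very weak background vorticity cancels the far field. One application of Schauder's theorem couples these steps.

Several ingredients come from earlier work.

- The use of different vorticity functions in different regions is from [2]. The passage from $\Omega=0$ to general $\Omega$ is from [1].
- Compact support through non-Lipschitz absorption goes back to [5]. Its use to obtain $C^\infty$ Euler flows, through Harnack's inequality and rescaling, is due to [3]. Lemma 7(c) is a quantitative form of their argument.
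- Nested polygons of vortices [6] and the desingularization of point vortices (see [7]) are classical.
- The treatment of a bounded nonlinearity by compactness and a fixed point is borrowed from approximate controllability [8].

## 2. Preliminaries

We identify $\mathbb R^2$ with $\mathbb C$. We write $B_r$ for the disc of radius $r$ about $0$, and $\mathcal H_N$ for the real harmonic polynomials of degree at most $N$. Set
$$G\omega=\tfrac1{2\pi}\log|\cdot|*\omega .$$
Densities are always extended by zero. The operator $G$ is bounded from $L^4(B_r)$ to $C^1(\overline B_{r'})$ for all $r,r'$.

We use standard elliptic theory [9] and the following facts.

- **Walsh–Lebesgue theorem** [10]. Let $X\subset\mathbb R^2$ be compact with connected complement. Every function continuous on $X$ and harmonic in its interior is a uniform limit on $X$ of harmonic polynomials.
- **Unique continuation** [11, §17.2]. If $u\in W^{2,2}_{\rm loc}(\mathbb R^2)$ satisfies $|\Delta u|\le C|u|$ and vanishes on a nonempty open set, then $u\equiv0$.
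- For $\sigma>1$, the class $\mathrm{Gev}^\sigma$ contains cutoff functions. It is stable under products, composition and inversion of diffeomorphisms.

The next lemma is classical [12]. We include a proof because we need the constant to be uniform.

**Lemma 3.** *Let $\sigma\ge1$, and let $U\in C^\infty(\overline B_1)$ solve $\Delta U=\Phi(U)$. Suppose that $|U|\le\Lambda$ and $|\Phi^{(j)}(U)|\le\Lambda^{j+1}j!^\sigma$ for all $j\geq0$. Then $|\partial^\alpha U|\le C^{|\alpha|+1}|\alpha|!^\sigma$ on $B_{1/2}$, with $C=C(\Lambda)$.*

*Proof.* Let $n_k=\max_{|\alpha|=k}\sup(1-|x|)^k|\partial^\alpha U|$, and let $n_k'$ be the same quantity for $\Phi(U)$. The gradient estimate for Poisson's equation, on the disc of radius $(1-|x|)/(k+1)$ about $x$, gives
$$n_{k+1}\le C_0\big((k+1)n_k+n_k'\big)$$
with an absolute constant $C_0$. Put $a=8C_0\Lambda$ and $B=\max(8C_0,32\Lambda a)$.

We claim that $n_k\le aB^{k-1}k!^\sigma k^{-2}$ for $k\ge1$. This holds for $k=1$. Assume it up to $k$. For positive integers with $k_1+\dots+k_m=k$ we have $m!\prod k_i!\le k!$, and the sum of $\prod k_i^{-2}$ over all such $m$-tuples is at most $16^mk^{-2}$. Faà di Bruno's formula therefore gives
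$$n_k'\le k!\sum_{m=1}^k\Lambda^{m+1}m!^{\sigma-1}\sum_{k_1+\dots+k_m=k}\prod_i\frac{n_{k_i}}{k_i!}\le\frac{\Lambda B^kk!^\sigma}{k^2}\sum_{m\ge1}\Big(\frac{16\Lambda a}B\Big)^m\le\frac{\Lambda B^kk!^\sigma}{k^2}.$$
Hence $n_{k+1}\le\frac a4B^k(k+1)!^\sigma k^{-2}$, which closes the induction. ∎

From now on $\sigma>2$ is fixed. By elliptic bootstrapping and Lemma 3, a continuous solution of $\Delta U=\Phi(U)$ with $\Phi\in\mathrm{Gev}^\sigma$ belongs to $\mathrm{Gev}^\sigma$. Such a solution is steady.

## 3. The local problem

Assume $K\neq\emptyset$. Choose a compact set $X\subset O$ with connected complement and with $K\subset\operatorname{int}X$. For instance, take the closed $\tau$-neighbourhood of $K$ with its holes filled in. These sets decrease to $K$ as $\tau\downarrow0$, because each point outside $K$ can be joined to infinity avoiding $K$.

Only finitely many components of $O$ meet $X$. Add constants to $\phi_*$ on them so that the corresponding pieces of $X$ are mapped into disjoint compact intervals. We may then assume that $\Delta\phi_*=F_*(\phi_*)$ near $X$ with a single $F_*\in C_c^\infty(\mathbb R)$. The function
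$$h_*=\phi_*-G\big(1_XF_*(\phi_*)\big)$$
is continuous on $X$ and harmonic in $\operatorname{int}X$.

**Lemma 4.** *For every $\varepsilon_0>0$ there exist:*

- *a compactly supported $F\in\mathrm{Gev}^\sigma(\mathbb R)$ with $\|F\|_{C^j}\le\|F_*\|_{C^j}$ for all $j$;*
- *an integer $N_0$ and a number $\eta>0$;*
- *a bounded continuous map $e\mapsto(\psi[e],p[e])\in C(X)\times\mathcal H_{N_0}$, defined for $\|e\|_{C(X)}\le\eta$,*

*such that $\|\psi[e]-\phi_*\|_{C(X)}\le\varepsilon_0$ and*
$$\psi[e]=G\big(1_XF(\psi[e])\big)+h_*+p[e]+e\quad\text{on }X.\tag{1}$$

*Proof.* Let $V=1_XF_*'(\phi_*)$ and $\mathcal L\varphi=\varphi-G(V\varphi)$. On $C(X)$ this operator is the identity minus a compact operator. Its range is therefore closed and has finite codimension.

Suppose a measure $\nu$ on $X$ annihilates this range and all harmonic polynomials. By Fubini's theorem, $\nu=V\,G\nu\,dx$. Since $G\nu\in L^2_{\rm loc}$, it follows that $G\nu\in W^{2,2}_{\rm loc}$ and $\Delta G\nu=V\,G\nu$. For large $|x|$, the function $\log|x-\cdot|$ is a uniform limit on $X$ of harmonic polynomials, so $G\nu(x)=0$. Unique continuation gives $G\nu=0$, and hence $\nu=0$.

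Thus $\operatorname{ran}\mathcal L+\mathcal H_{N_0}=C(X)$ for some $N_0$. Consider the $C^1$ map
$$(\psi,p,F,e)\mapsto\psi-G(1_XF(\psi))-h_*-p-e$$
from $C(X)\times\mathcal H_{N_0}\times C_b^2(\mathbb R)\times C(X)$ to $C(X)$. It vanishes at $(\phi_*,0,F_*,0)$. Its derivative in $(\psi,p)$ at that point is onto and has finite-dimensional kernel. The implicit function theorem gives a zero $(\psi,p)$ depending continuously on $(F,e)$ near $(F_*,0)$, equal to $(\phi_*,0)$ at that point.

Take for $F$ the convolution of $F_*$ with a sufficiently concentrated nonnegative Gevrey mollifier, and take $\eta$ small. ∎

## 4. A controllable point vortex equilibrium

For $q=(z,\Gamma)\in\mathbb C^J\times\mathbb R^J$, with the $z_j$ distinct and nonzero, define
$$E_j(q)=\sum_{i\ne j}\frac{\Gamma_i}{z_j-z_i},\qquad\mathcal F_j(q)=\Gamma_j\overline{E_j(q)},\qquad m_n(q)=\sum_j\Gamma_jz_j^{-n}.$$
Here $\overline{E_j}$ is the gradient at $z_j$ of $\sum_{i\neq j}\Gamma_i\log|x-z_i|$. The numbers $m_n$ determine the nonconstant Taylor coefficients at $0$ of $\sum_j\Gamma_j\log|x-z_j|$.

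A *rigid field* is a vector field $\mathsf r(x)=a+bx^\perp$ with $a\in\mathbb R^2$ and $b\in\mathbb R$. For $J\ge2$, let $Z(z)\subset\mathbb R^{2J}$ be the three-dimensional space of vectors $(\mathsf r(z_j))_j$. Since $(\mathsf r(z_j)-\mathsf r(z_i))\cdot(z_j-z_i)=0$, we always have
$$\mathcal F(q)\perp Z(z).\tag{2}$$

**Lemma 5.** *For every $N\ge3$ there is a configuration $q^0=(z^0,\Gamma^0)$ with*
$$\Gamma_j^0\ne0,\qquad\sum_j\Gamma^0_j>1,\qquad\mathcal F(q^0)=0,\qquad m_1(q^0)=\dots=m_N(q^0)=0,$$
*and with the following property. If $\Pi_0$ is the orthogonal projection onto $Z(z^0)^\perp$, then*
$$q\mapsto\big(\Pi_0\mathcal F(q),m_1(q),\dots,m_N(q)\big)\in Z(z^0)^\perp\times\mathbb C^N$$
*is a submersion at $q^0$.*

*Proof.* **The configuration.** Set
$$M=2N+2,\quad\kappa=\frac{M-1}2,\quad\alpha=1+\sqrt{2M-1},\quad\beta=1-\sqrt{2M-1},\quad P=\frac{\alpha^2}4,\quad Q=\frac{\beta^2}4 .$$
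Then
$$P+Q=M,\qquad PQ=\kappa^2,\qquad0<Q<\kappa,\qquad\alpha\kappa+\beta P=\beta\kappa+\alpha Q=0 .$$
Put vortices of strength $\alpha$ at the roots of $z^M=P$ (ring 1), and vortices of strength $\beta$ at the roots of $z^M=-Q$ (ring 2). The total strength is $2M$, and $m_n=0$ for $1\le n<M$.

For $1\le m\le M$, partial fractions give
$$\sum_{\zeta^M=c}\frac{\zeta^m}{z-\zeta}=\frac{Mcz^{m-1}}{z^M-c},\qquad\sum_{\zeta^M=z^M,\ \zeta\ne z}\frac{\zeta^m}{z-\zeta}=(m-1-\kappa)z^{m-1}.\tag{3}$$
The sums with $m=0$ follow from those with $m=M$. Thus $z_jE_j=\alpha\kappa+\beta P=0$ on ring 1, and $z_jE_j=\beta\kappa+\alpha Q=0$ on ring 2.

By (2), the range of $D\mathcal F(q^0)$ lies in $Z(z^0)^\perp$. Also $D\mathcal F_j=\Gamma_j\overline{DE_j}$ at $q^0$. It therefore suffices to show that the range $\mathcal R$ of $D(E,m)(q^0)$ has real codimension at most $3$ in $\mathbb C^{2M}\times\mathbb C^N$.

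**The linearization.** We temporarily allow complex $\delta\Gamma_j$. For $0\le\ell<M$, a *variation of mode $\ell$* is one of the form
$$\Gamma_j\,\delta z_j=a_i\,z_j^{\ell+1},\qquad\delta\Gamma_j=c_i\,z_j^\ell\qquad\text{on ring }i,$$
with $a_1,a_2,c_1,c_2\in\mathbb C$. Put $L=\ell(M-\ell)$. For $z$ on ring 1, the identities (3) and the derivative of the first one yield
$$\sum_{\text{ring }1,\ \zeta\ne z}\frac{z^{\ell+1}-\zeta^{\ell+1}}{(z-\zeta)^2}=\Big(\kappa-\frac L2\Big)z^{\ell-1},$$
$$\sum_{\text{ring }2}\frac{\zeta^{\ell+1}}{(z-\zeta)^2}=(\ell Q-\kappa^2)z^{\ell-1},\qquad\sum_{\text{ring }2}\frac{1}{(z-\zeta)^2}=\frac{P(1-Q)}{z^2}.$$
The same formulas hold with the two rings exchanged and with $P,Q$ exchanged. Insert them in
$$\delta E_j=\sum_{i\neq j}\frac{\delta\Gamma_i}{z_j-z_i}-\sum_{i\ne j}\Gamma_i\frac{\delta z_j-\delta z_i}{(z_j-z_i)^2}.$$
We obtain $\delta E_j=I_iz_j^{\ell-1}$ on ring $i$, where for $\ell\ge1$
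$$\begin{aligned}I_1&=(\tfrac L2-\kappa Q)a_1+(\ell Q-\kappa^2)a_2+(\ell-1-\kappa)c_1-Qc_2,\\I_2&=(\ell P-\kappa^2)a_1+(\tfrac L2-\kappa P)a_2-Pc_1+(\ell-1-\kappa)c_2.\end{aligned}\tag{4}$$
For $\ell=0$ the coefficients of $a_1,a_2$ are still given by (4), and those of $c_1$ are $(\kappa,Q)$. For $1\le n\le N$ we have $\delta m_n=0$ unless $n=\ell$, in which case
$$\delta m_\ell=M(c_1+c_2-\ell a_1-\ell a_2).$$

The target thus splits as $\bigoplus_{\ell=0}^{M-1}Y_\ell$, and variations of mode $\ell$ are mapped into $Y_\ell$. The space $Y_\ell$ has coordinates $(I_1,I_2,\delta m_\ell)$ if $1\le\ell\le N$, and $(I_1,I_2)$ otherwise.

A variation of mode $\ell\geq1$ acquires real $\delta\Gamma$ when we add $\overline{\delta\Gamma}$ to it, and the added variation has mode $M-\ell$. Hence:

$(*)$ If $\mathcal R$ contains the images of all variations of mode $M-\ell$, then it contains the images of all variations of mode $\ell$.

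**The range.** We go through the modes in five cases.

1. *$N<\ell\le M-2$.* The determinant of the $(a_1,a_2)$ block in (4) is $L(L-M+1)/4\neq0$. So $Y_\ell\subset\mathcal R$.

2. *$2\le\ell\le N$.* Take $c_i=\ell a_i$, so that $\delta m_\ell=0$. The map $(a_1,a_2)\mapsto(I_1,I_2)$ then has matrix
$$\begin{pmatrix}\binom\ell2-\kappa Q&-\kappa^2\\-\kappa^2&\binom\ell2-\kappa P\end{pmatrix},$$
with determinant $\binom\ell2\big(\binom\ell2-\binom M2\big)\ne0$. Other choices of $c_i$ give $\delta m_\ell\neq0$, so mode $\ell$ maps onto $Y_\ell$. By case 1 and $(*)$, $Y_\ell\subset\mathcal R$.

3. *$\ell=1$.* All images lie in the complex hyperplane $\{\alpha I_1+\beta I_2=0\}$ of $Y_1$, because $\sum\Gamma_jE_j\equiv0$. For $c_1=c_2=0$ we have
$$I_1=\kappa(1-Q)a_1+(Q-\kappa^2)a_2,\qquad\delta m_1=-M(a_1+a_2).$$
These forms are independent, since $\kappa(1-Q)-(Q-\kappa^2)=(\kappa-Q)(1+\kappa)\ne0$. So $\mathcal R$ contains the whole hyperplane, which has real codimension $2$ in $Y_1$.

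4. *$\ell=M-1$.* The determinant of the $(c_1,c_2)$ block is $2-M\ne0$. By case 3 and $(*)$, $Y_{M-1}\subset\mathcal R$.

5. *$\ell=0$.* Varying $a_1$ gives the complex line spanned by $(Q,\kappa)$. The real variation $c_1=1$ gives $(\kappa,Q)$, which is not on that line. So $\mathcal R\cap Y_0$ has real codimension at most $1$ in $Y_0$.

The total real codimension is at most $3$. ∎

## 5. Smooth vortex cores

**Lemma 6.** *There exist a bounded nonnegative $\gamma\in\mathrm{Gev}^\sigma(\mathbb R)$ vanishing on $[0,\infty)$, a number $\eta_1>0$, and a continuous map*
$$h\mapsto(w,c,a)\in C(\overline B_2)\times\mathbb R\times\mathbb R^2,\qquad\|h\|_{C(\overline B_2)}\le\eta_1,$$
*with the following properties. We have $w>0$ for $3/2\le|\xi|\le2$, and the density $\rho=\rho[h]=1_{B_2}\gamma(w)$ satisfies*
$$w=G\rho+h+c+a\cdot\xi\ \text{ on }\overline B_2,\qquad\int\rho\,d\xi=2\pi,\qquad\int\xi\rho\,d\xi=0 .\tag{5}$$

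*Proof.* Let $r_0=9/10$. Choose a nonincreasing function $\zeta(r)$ in $\mathrm{Gev}^\sigma$ which is constant on $[0,r_0]$, vanishes on $[1,\infty)$, and satisfies $\int\zeta r\,dr=1$. The radial function $W=G\zeta$ has $W'>0$ for $r>0$, and $W=\log r$ for $r\ge1$. Define $\gamma$ by $\gamma(W(r))=\zeta(r)$, and set $\gamma=\zeta(0)$ below $W(0)$. Then $\gamma\in\mathrm{Gev}^\sigma$, and $(W,0,0)$ solves (5) for $h=0$.

The linearization of (5) in $(w,c,a)$ is Fredholm of index zero. By the implicit function theorem, it suffices to prove that it is injective.

Put $V=-\gamma'(W)=-\zeta'/W'\ge0$. An element of the kernel satisfies
$$\dot w=-G(V\dot w)+\dot c+\dot a\cdot\xi,\qquad\int V\dot w=0,\qquad\int\xi V\dot w=0 .$$
The first equation extends $\dot w$ to a solution of $\Delta\dot w+V\dot w=0$ on $\mathbb R^2$. Its angular Fourier coefficients are regular at $0$ and solve
$$w_n''+r^{-1}w_n'-n^2r^{-2}w_n+Vw_n=0 .$$
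The function $W'$ solves this equation for $|n|=1$.

*Case $|n|\ge2$.* We have $w_n=O(r^{|n|})$ at $0$ and $w_n=O(r^{-|n|})$ at infinity. So $Y=w_n/W'$ tends to zero at both ends. It solves $(rW'^2Y')'=(n^2-1)r^{-1}W'^2Y$, and the maximum principle gives $Y=0$.

*Case $|n|=1$.* The coefficient $w_n$ is a multiple of $W'$. It vanishes because $\int\xi V\dot w=0$ and $\int VW'r^2\,dr>0$.

*Case $n=0$.* The coefficient $w_0$ is a multiple of the solution $Y$ of $(rY')'=-rVY$ that equals $1$ on $[0,r_0]$. On $[r_0,1]$ we have $rW'\ge\zeta(0)r_0^2/2$, so $\int Vr\,dr\le2r_0^{-2}$. As long as $Y\geq0$, we therefore have $Y\le1$ and $-rY'\le2r_0^{-2}$. It follows that
$$Y\ge1-2r_0^{-2}\log(1/r_0)>0\quad\text{on }[0,1].$$
The condition $\int V\dot w=0$ now forces $w_0=0$.

Thus $\dot w=0$, and then $\dot c=0$ and $\dot a=0$. Finally, $w>0$ for $|\xi|\ge3/2$ if $\eta_1$ is small. ∎

## 6. Screening the far field

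Let $s=\sigma-1>1$. Fix a continuous nondecreasing function $f:\mathbb R\to[0,1]$, of class $\mathrm{Gev}^\sigma$ on $(0,\infty)$, such that
$$f=0\text{ on }(-\infty,0],\qquad f(t)=t\log^{2s}(1/t)\text{ for small }t>0,\qquad f=1\text{ on }[1,\infty).$$

**Lemma 7.** *Let $\mathcal W$ be a bounded subset of $L^4(B_R)$ whose elements satisfy $\int\omega\ge1$. There are $\mu_0,C>0$ such that, for $0<\mu\le\mu_0$ and $\omega\in\mathcal W$, the equation*
$$-\Delta u+\mu f(u)=\omega\quad\text{in }\mathbb R^2\tag{6}$$
*has a compactly supported solution $0\le u\in W^{2,4}(\mathbb R^2)$ with the following properties.*

*(a) $u\ge2$ on $\overline B_R$.*

*(b) The function $S=-u-G\omega$ satisfies $|\nabla S|\le C\sqrt\mu$. For fixed $\mu$, the map $\omega\mapsto S$ is continuous from $\mathcal W\subset L^4$ to $C^1(\overline B_R)$.*

*(c) Outside $\overline B_R$, the function $u$ is steady and of class $\mathrm{Gev}^\sigma$.*

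*Proof.* Uniformly in $\omega\in\mathcal W$, the function $G\omega$ is bounded on $\overline B_R$ and tends to $+\infty$ at infinity. Choose $c$ and $R_1>R$ such that $c-G\omega\ge2$ on $\overline B_R$ and $c-G\omega\le-1$ on $\partial B_{R_1}$. Let $\mu_0=4/R_1^2$.

For $T>R_1$, let $u\in W^{2,4}\cap H^1_0(B_T)$ solve (6) in $B_T$. Since $f$ is bounded and nondecreasing, this solution exists by convex minimization, it is unique, and the comparison principle holds.

**Positivity and (a).** Let $m=-\min u\ge0$ and $\underline u=c-G\omega+\mu|x|^2/4$. Then $-\Delta(u+m-\underline u)=\mu(1-f(u))\ge0$, and $u+m\ge0\geq\underline u$ on $\partial B_{R_1}$. Hence $u+m\ge\underline u\geq2$ on $\overline B_R$.

Suppose that $m>0$. The minimum points of $u$ then lie in $B_T\setminus\overline B_R$, and $u$ is harmonic near each of them. They form an open and closed subset of $B_T$, which is impossible. So $m=0$. This gives $u\ge0$ and (a).

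**Compact support.** Let $B'$ be the disc about $0$ with $\mu|B'|=\int\omega$. For fixed $\mu$, the function $G(\mu1_{B'}-\omega)$ is bounded on $\mathbb R^2$, uniformly in $\omega$. After we add a constant that makes it at least $1$, it is a supersolution of (6). So $u\le\Lambda$, with $\Lambda$ independent of $T$ and $\omega$.

Because $s>1$,
$$\tau=\int_0^\Lambda\Big(2\mu\int_0^tf\Big)^{-1/2}dt<\infty .$$
Hence $b''=\mu f(b)$ has a nonincreasing $C^2$ solution on $[0,\infty)$ with $b(0)=\Lambda$ and $b=0$ on $[\tau,\infty)$. For each unit vector $n$, comparison on $B_T\cap\{x\cdot n>R\}$ gives $u\le b(x\cdot n-R)$. Thus $u=0$ for $|x|\ge R+\tau$. Fix $T>\max(R_1,R+\tau)$ and extend $u$ by zero.

**Proof of (b).** Compact support gives $S=-G(\mu f(u))$ and $\int\mu f(u)=\int\omega$. Also $0\le\mu f(u)\le\mu$. Splitting the integral for $\nabla S$ at distance $\mu^{-1/2}$ gives the bound.

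The energy estimate shows that $u\in H^1_0(B_T)$ depends continuously on $\omega$. So does $f(u)\in L^4(B_T)$, and therefore so does $S\in C^1(\overline B_R)$.

**Proof of (c).** Near points where $u>0$ the claim follows from Lemma 3. It remains to consider a neighbourhood of $\{u=0\}$.

Suppose that $u(x_0)=e^{-L}$ with $L$ large, and set $U(y)=e^Lu(x_0+L^{-s}y)$ for $y\in B_2$. Since $u$ is Lipschitz, it is small on the corresponding disc, and by (a) this disc does not meet $\overline B_R$. Hence
$$\Delta U=\Phi_L(U),\qquad\Phi_L(t)=\mu t\Big(1-\frac{\log t}L\Big)^{2s},\qquad U(0)=1 .$$
Since $0\le U<e^L$, we have $0\le\Phi_L(U)\le C(1+U)$. Harnack's inequality for $1+U$ gives $U\le C$ on $B_1$. The gradient estimate then gives $|U-1|\le1/2$ on a disc $\overline B_r$, with $r$ independent of $x_0$.

The functions $\Phi_L$ are holomorphic and uniformly bounded on $\{|t-1|\le3/4\}$. Lemma 3 with exponent $1$ therefore applies uniformly. For $|\alpha|=k$ it gives
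$$|\partial^\alpha u(x_0)|\le C^{k+1}k!\,L^{sk}e^{-L}.\tag{7}$$

The right side of (7) is at most $C_ku(x_0)^{3/4}$. If $u(x_1)=0$, then $u(x)=O(|x-x_1|^{3/2})$, because $u$ is nonnegative and of class $C^{1,1/2}$. So each $\partial^\alpha u$, extended by zero from $\{u>0\}$, is $O(|x-x_1|^{9/8})$. By induction on $|\alpha|$, the function $u$ is smooth across $\{u=0\}$ and all its derivatives vanish there.

Finally, $L^{sk}e^{-L}\le s^{sk}k!^s$, so (7) is a Gevrey bound of order $s+1=\sigma$. The steady equation holds on $\{u=0\}$ because $\nabla u=0$ there. ∎

## 7. Proof of Theorem 1

Fix $\varepsilon_0>0$, and take $F,N_0,\eta,\psi[e],p[e]$ from Lemma 4. The set $X$ lies in the plane of the variable $y$. The vortices will lie in the plane of $x=\lambda y$, with $\lambda$ small. The parameters are chosen in the order $N,q^0,R,\lambda,\mu$.

### Step 1. The degree $N$

Fix $L_0\geq1$ with $X\subset B_{L_0}$. Let $\theta$ be any compactly supported measurable function with $|\theta|\le\|F\|_\infty$ and $\theta=0$ on $X$. Let $T\theta\in\mathcal H_2$ be the second-order Taylor polynomial at $0$ of $G(\theta1_{\{|y|>2L_0\}})$, and put
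$$\widetilde G\theta=G\theta-T\theta .$$

For $|y|\le L_0$ and $|y'|>2L_0$, the third derivatives in $y$ of $\log|y-y'|$ are $O(|y'|^{-3})$, which is integrable at infinity. Hence $\widetilde G\theta$ is bounded in $C^1(\overline B_{L_0})$, *independently of the size of the support of $\theta$*.

The functions $h_*-\widetilde G\theta$ therefore lie in a compact set $\mathcal K\subset C(X)$ whose elements are harmonic in $\operatorname{int}X$. By the Walsh–Lebesgue theorem, $\mathcal K$ is covered by finitely many open balls of radius $\eta/2$ centred at harmonic polynomials. A subordinate partition of unity gives an integer $N\ge\max(N_0,3)$ and a bounded continuous map
$$\Pi:\mathcal K\to\mathcal H_N,\qquad\|\Pi(h)-h\|_{C(X)}\le\eta/2 .$$

### Step 2. The unknowns

Apply Lemma 5 with this $N$. On a closed ball $\mathcal D$ about $0$ in $Z(z^0)^\perp\times\mathbb C^N$ there is a continuous map $t\mapsto q(t)=(z,\Gamma)$ with
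$$q(0)=q^0,\qquad\big(\Pi_0\mathcal F(q(t)),m(q(t))\big)=t.\tag{8}$$
Shrink $\mathcal D$ so that the following hold throughout it:

- the points $0,z_1,\dots,z_J$ are uniformly separated;
- the $\Gamma_j$ are bounded away from zero, and $\sum\Gamma_j\ge1$;
- $Z(z^0)\cap Z(z)^\perp=\{0\}$.

Then fix $R$ so large that, for all $t\in\mathcal D$, we have $|z_j|\le R-1$ and
$$\sum_j\Gamma_j\log\frac{|x-z_j|}{|z_j|}\ge2\quad\text{for }|x|=R.\tag{9}$$

Let $\lambda>0$ be small and put $A=\lambda^{N+1/2}$. Let $\mathcal C$ be the closed convex set of tuples $(t,h_1,\dots,h_J,e,\theta)$ with
$$t\in\mathcal D,\qquad\|h_j\|_{C(\overline B_2)}\le\eta_1,\qquad\|e\|_{C(X)}\le\eta,\qquad\theta\in L^4(B_{R/\lambda}\setminus X),\quad|\theta|\le\|F\|_\infty .$$
Below, the constants $C$ and the terms $O(\cdot)$ are uniform on $\mathcal C$ and independent of $\lambda$.

To each tuple we associate the densities
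$$\vartheta=1_XF(\psi[e])+\theta,\qquad g(x)=A\lambda^{-2}\vartheta(x/\lambda),$$
$$\omega_j(x)=\Gamma_j\lambda^{-2}\rho[h_j]\Big(\frac{x-z_j}\lambda\Big),\qquad\omega=g+\sum_j\omega_j .$$
We have $|g|\le C\lambda^{3/2}$ and $\int\omega_j=2\pi\Gamma_j$. So, for fixed small $\lambda$, the densities $\omega$ form a set to which Lemma 7 applies. Fix $\mu=\mu(\lambda)$ so small that the resulting functions $u$ and $S$ satisfy
$$\mu\le A,\qquad|\nabla S|\le A.\tag{10}$$

### Step 3. Forces and moments

Let $\Theta_j=G(\omega-\omega_j)+S$ be the external stream function acting on the $j$-th core. Each $\omega_i$ has one sign and is supported within distance $2\lambda$ of $z_i$. Together with (10) and the bound on $g$, this gives $\nabla\Theta_j=\overline{E_j(q)}+O(\lambda)$ for $|x-z_j|\le2\lambda$. It also gives
$$\widetilde{\mathcal F}_j:=\frac1{2\pi}\int\omega_j\nabla\Theta_j=\mathcal F_j(q)+O(\lambda),\qquad\widetilde m_n:=\frac1{2\pi}\sum_j\int\frac{\omega_j(x)}{x^{n}}\,dx=m_n(q)+O(\lambda).\tag{11}$$

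The function $H=G\sum_j\omega_j$ is harmonic and bounded in a fixed disc about $0$. In a smaller fixed disc,
$$H(x)=H(0)-\operatorname{Re}\sum_{n=1}^N\frac{\widetilde m_n}nx^n+H_N(x),\qquad H_N(0)=0,\quad|\nabla H_N(x)|\le C|x|^N.\tag{12}$$

The polynomial that we want the vortices to generate is
$$p=p[e]+\Pi(h_*-\widetilde G\theta)-T\theta\in\mathcal H_N.$$
Write it as $p(y)=p(0)-\operatorname{Re}\sum_{n=1}^N\frac{b_n}ny^n$. The first two summands of $p$ are bounded. The nonconstant coefficients of $T\theta$ are $O(1/\lambda)$, because $\theta$ vanishes outside $B_{R/\lambda}$. So $b_1,b_2=O(1/\lambda)$, and $b_n=O(1)$ for $n\geq3$. Since $N\ge3$,
$$|A\lambda^{-n}b_n|\le C\lambda^{1/2}\qquad(1\le n\le N).\tag{13}$$

Finally, define on the whole plane
$$\psi(y)=G\vartheta(y)+p(0)+A^{-1}\big[(H+S)(\lambda y)-(H+S)(0)\big],\qquad\Psi(x)=A\psi(x/\lambda).\tag{14}$$
The difference $Gg(\lambda y)-A\,G\vartheta(y)$ is constant. Hence
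$$\Psi=G\omega+S+\text{const}=\text{const}-u,\qquad\Delta\Psi=g+\sum_j\omega_j-\mu f(u).\tag{15}$$
In particular, $\nabla\psi$ has compact support. Also $\psi(0)=G\vartheta(0)+p(0)=O(1)$, because $G\theta$ and $-T\theta$ combine into $\widetilde G\theta$.

### Step 4. The fixed point

Define a map on $\mathcal C$ by
$$\begin{aligned}
t'&=t-\Big(\Pi_0\widetilde{\mathcal F},\ (\widetilde m_n-A\lambda^{-n}b_n)_{n=1}^N\Big),\\
h_j'(\xi)&=\Gamma_j^{-1}\big[\Theta_j(z_j+\lambda\xi)-\Theta_j(z_j)\big],\\
e'(y)&=\big[\Pi(h_*-\widetilde G\theta)-(h_*-\widetilde G\theta)\big](y)+A^{-1}\big[H_N(\lambda y)+S(\lambda y)-S(0)\big],\\
\theta'&=F(\psi)\quad\text{on }B_{R/\lambda}\setminus X .
\end{aligned}$$
We estimate the four components.

- By (8), (11) and (13), $|t'|\le C\lambda^{1/2}$.
- The bound on $\nabla\Theta_j$ gives $\|h_j'\|_{C^1(\overline B_2)}\le C\lambda$.
- The first term of $e'$ has norm at most $\eta/2$ and lies in a compact subset of $C(X)$. By (10) and (12), the second term has $C^1(\overline B_{L_0})$-norm at most $C\lambda^{1/2}$.
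- We have $|\theta'|\le\|F\|_\infty$. For fixed $\lambda$, the functions $\psi$ are bounded in $C^1(\overline B_{R/\lambda})$, so the functions $\theta'$ form a relatively compact subset of $L^4$.

For small $\lambda$, the map therefore sends $\mathcal C$ into a compact subset of $\mathcal C$.

The map is continuous. Indeed, $\vartheta$, $g$ and the $\omega_j$ depend continuously on the tuple in $L^4$, by Lemmas 4 and 6. The remaining quantities are then continuous by Lemma 7(b) and the continuity of $G$, $T$ and $\Pi$.

Schauder's theorem gives a fixed point. We consider this fixed point from now on.

### Step 5. The equations at the fixed point

From $t'=t$ we get
$$\widetilde{\mathcal F}\in Z(z^0),\qquad\widetilde m_n=A\lambda^{-n}b_n\quad(1\le n\le N).\tag{16}$$
Insert (16) and (12) in (14). On $X$ this gives
$$\begin{aligned}\psi&=G\vartheta+p+A^{-1}\big[H_N(\lambda y)+S(\lambda y)-S(0)\big]\\&=G\big(1_XF(\psi[e])\big)+h_*+p[e]+e'.\end{aligned}$$
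Since $e'=e$, equation (1) yields
$$\psi=\psi[e]\quad\text{on }X.\tag{17}$$

Together with $\theta'=\theta$, this shows that $\vartheta=F(\psi)$ on $B_{R/\lambda}$. Equivalently,
$$g=1_{B_R}\widehat F(\Psi),\qquad\widehat F(\tau)=A\lambda^{-2}F(\tau/A).\tag{18}$$
For small $\lambda$, the support of $\widehat F$ lies in $(-1,1)$. On $\partial B_R$, by (9), (10) and (15),
$$\Psi(x)=\Psi(0)+H(x)-H(0)+O(\lambda)\ge2-C\lambda>1 .$$
Hence $\widehat F(\Psi)=0$ near $\partial B_R$, and the cutoff in (18) creates no discontinuity.

Let $(w_j,c_j,a_j)$ be the triple associated with $h_j$ by Lemma 6. We have $\Psi=G\omega_j+\Theta_j+\text{const}$. So $h_j'=h_j$ and (5) give
$$\Psi(z_j+\lambda\xi)=\Gamma_j\big(w_j(\xi)-a_j\cdot\xi\big)+\text{const}\qquad(|\xi|\le2).\tag{19}$$
In particular, $w_j\in C^1$.

### Step 6. The vectors $a_j$ vanish

Let $\mathsf r$ be a rigid field. The function $u\in W^{2,4}$ has compact support and $D\mathsf r$ is antisymmetric, so integration by parts gives
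$$\int\Delta\Psi\;\mathsf r\cdot\nabla\Psi=0 .$$
The fields $g\nabla\Psi$ and $f(u)\nabla\Psi$ are the gradients of the compactly supported $C^1$ functions $1_{B_R}\int_1^\Psi\widehat F$ and $-\int_0^uf$. Since $\operatorname{div}\mathsf r=0$, they do not contribute to this integral. By (15),
$$\sum_j\int\omega_j\,\mathsf r\cdot\nabla\Psi=0.\tag{20}$$

The field $1_{B_2}\gamma(w_j)\nabla w_j$ is also the gradient of a compactly supported function. Using (19), the two integral conditions in (5), and the fact that $\mathsf r$ is affine, we obtain
$$\frac1{2\pi}\int\omega_j\,\mathsf r\cdot\nabla\Psi=-\lambda^{-1}\Gamma_j^2\,a_j\cdot\mathsf r(z_j).\tag{21}$$

Take $\mathsf r$ constant in (21). The kernel of $\nabla G$ is odd, so $\int\omega_j\nabla G\omega_j=0$, and we find
$$\widetilde{\mathcal F}_j=-\lambda^{-1}\Gamma_j^2a_j .$$
Now (20) and (21) say that $\widetilde{\mathcal F}\perp Z(z)$. By (16), $\widetilde{\mathcal F}\in Z(z^0)\cap Z(z)^\perp=\{0\}$. Hence $a_j=0$ for all $j$.

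### Step 7. Conclusion

By Lemma 7(a), $f(u)=1$ near $\overline B_R$. By (18) and (19), on the disc $|x-z_j|<2\lambda$ we have
$$\Delta\Psi=\widehat F(\Psi)-\mu+\Gamma_j\lambda^{-2}\gamma\big(\Psi/\Gamma_j+\text{const}\big).$$
Near every other point of $\overline B_R$ we have $\Delta\Psi=\widehat F(\Psi)-\mu$. So $\Psi$ is steady and of class $\mathrm{Gev}^\sigma$ near $\overline B_R$. By Lemma 7(c), the same holds outside $\overline B_R$.

Thus $\psi\in\mathrm{Gev}^\sigma(\mathbb R^2)$ is steady, and $\nabla\psi$ has compact support. By (17) and (10),
$$\|\psi-\phi_*\|_{C(X)}\le\varepsilon_0,\qquad\Delta\psi=F(\psi)-\mu\lambda^2/A\ \text{ in }\operatorname{int}X,\qquad0<\mu\lambda^2/A\le1 .$$

Now let $\varepsilon_0\to0$. The functions $F$ stay bounded in every $C^j$. Interior estimates therefore bound the functions $\psi$ in every $C^j$ on compact subsets of $\operatorname{int}X$. They converge uniformly to $\phi_*$, so they converge in $C^{k+1}(K)$. This proves the theorem for $\Omega=0$.

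For general $\Omega$ we argue as in [1]. Take a radial, compactly supported $\chi\in\mathrm{Gev}^\sigma$ equal to $1$ on an open disc about $0$ that contains $K$ and $\operatorname{supp}\nabla\psi$. Set
$$\phi=\psi-\tfrac\Omega2(1-\chi)|x|^2 .$$
This function equals $\psi$ on that disc and is radial outside a slightly smaller one, so it is steady. The field $\nabla^\perp\phi+\Omega x^\perp$ vanishes outside $\operatorname{supp}\chi$. ∎

## 8. Consequences, and the hypothesis on $K$

*Proof of Corollary 2.* (a) Use $\phi_*$ as one of two local coordinates. The steady equation then says that $\Delta\phi_*$ is a smooth function of $\phi_*$ near the point. Apply Theorem 1 to a small closed disc.

(b) Let $O$ be the union of the open regions bounded by the $C_i$. Solve $\Delta\phi_*=1$ in $O$ with $\phi_*=0$ on $\partial O$. By Hopf's lemma, for small $\tau>0$ the level set $\{\phi_*=-2\tau\}$ consists of $m$ regular Jordan curves, which converge smoothly to the $C_i$ as $\tau\to0$.

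The set $K=\{\phi_*\le-\tau\}$ is a disjoint union of closed Jordan regions, so Theorem 1 applies to it. On each component of $K$, the difference $\phi-\phi_*$ is $C^{k+1}$-close to a constant. By the implicit function theorem, the $m$ curves persist as nearby streamlines of $\phi$.

(c) Every closed streamline of a locally radial function is a circle. Apply (b) to a curve that is not a circle. ∎

**Theorem 1 fails when $K$ is a circle.** Let $K$ be the unit circle, with outer normal $n$ and tangent $n^\perp$. If $\phi$ is steady on $\mathbb R^2$, then $w=\nabla^\perp\phi$ solves $\operatorname{div}(w\otimes w)+\nabla p=0$ for some pressure $p$. The divergence theorem and an integration by parts along $K$ give
$$0=\int_K\big[(w\cdot n)w+pn\big]=\int_K\Big[(w\cdot n)w-\big(n^\perp\cdot(w\cdot\nabla)w\big)n^\perp\Big].$$
The last expression is continuous in $w\in C^1(K)$. For the harmonic function $\phi_*=\log|x|+x_2$ it equals $(0,-2\pi)$, which reflects the Kutta–Joukowski lift. So this flow cannot be approximated in $C^1(K)$ by flows defined on the whole plane.

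## References

1. A. Enciso, A. J. Fernández, D. Ruiz, *Uniformly rotating Euler flows with compactly supported velocity*, arXiv:2511.12293.
2. A. Enciso, A. J. Fernández, D. Ruiz, *Smooth nonradial stationary Euler flows on the plane with compact support*, arXiv:2406.04414.
3. A. Enciso, A. J. Fernández, *A new approach to compactly supported stationary Euler flows*, arXiv:2610.37251.
4. J. Gómez-Serrano, J. Park, J. Shi, *Existence of non-trivial non-concentrated compactly supported stationary solutions of the 2D Euler equation with finite energy*, arXiv:2112.03821.
5. P. Bénilan, H. Brezis, M. G. Crandall, *A semilinear equation in $L^1(\mathbb R^N)$*, Ann. Scuola Norm. Sup. Pisa 2 (1975).
6. H. Aref, P. K. Newton, M. A. Stremler, T. Tokieda, D. L. Vainchtein, *Vortex crystals*, Adv. Appl. Mech. 39 (2003).
7. D. Smets, J. Van Schaftingen, *Desingularization of vortices for the Euler equation*, Arch. Ration. Mech. Anal. 198 (2010).
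8. C. Fabre, J.-P. Puel, E. Zuazua, *Approximate controllability of the semilinear heat equation*, Proc. Roy. Soc. Edinburgh Sect. A 125 (1995).
9. D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.
10. J. L. Walsh, *The approximation of harmonic functions by harmonic polynomials and by harmonic rational functions*, Bull. Amer. Math. Soc. 35 (1929).
11. L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.
12. A. Friedman, *On the regularity of the solutions of nonlinear elliptic and parabolic systems of partial differential equations*, J. Math. Mech. 7 (1958).
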